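# Unitary Yang–Baxter operators come from fusion categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a braided analogue of the Doplicher–Roberts embedding theorem: every finitely generated rigid C\*-tensor category with a unitary braiding maps to a unitary braided *fusion* category, up to abelian phases. We use it to identify the canonical link invariants of all unitary Yang–Baxter operators, and show that they form finitely many families in each dimension. We prove the open direction of the Rowell–Wang unitary localization conjecture. We reduce the Rowell–Wang conjecture on braid group images to the Property F conjecture, and prove it for all irreducible operators of prime-power dimension and all operators of dimension at most 5. This last step uses a block orthogonality theorem for modular categories.

## 1. Introduction

Galindo and Rodríguez Sierra [GRS] set out to classify the enhanced Yang–Baxter operators [T1] of a given dimension and their link invariants. They settled the case of a generic diagonal enhancement, where a list of solutions is available. We treat the unitary solutions, for which there is no such list.

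A *unitary R-matrix* is a unitary solution $R\in\operatorname{End}(V\otimes V)$ of the braid relation, where $V$ is a finite-dimensional Hilbert space. Its *dimension* is $\dim V$. It defines representations $\rho^R_n$ of $\mathbb CB_n$. An object $X$ of a braided category likewise defines $\rho_n^X:\mathbb CB_n\to\operatorname{End}(X^{\otimes n})$. One says that $R$ *localizes* $X$ if $\ker\rho^R_n=\ker\rho^X_n$ for all $n$.

A fusion category is *weakly integral* if $d_X^2\in\mathbb Z$ for all simple $X$. A braided fusion category has *Property F* if all the groups $\rho^X_n(B_n)$ are finite. Three conjectures organize the subject; see [GR2].

* **(Loc)** A simple object $X$ of a unitary braided fusion category is localized by a unitary R-matrix if and only if $d_X^2\in\mathbb Z$ [RW1, RW2].
* **(Img)** For every unitary R-matrix the groups $\rho_n^R(B_n)$ are virtually abelian, and they are finite if $R$ has finite order [RW1, GR1].
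* **(F)** Weakly integral unitary braided fusion categories have Property F [NR].

**Previous results.** Up to equivalence of their braid representations, unitary R-matrices have been classified in dimension 2 [D, CL] and in the involutive case [LPW]. Those with two eigenvalues are classified up to an existence question [L, GR2]. Dimension 3 was open. (Img) was known in these classified cases and for explicit families [GR1, GR2].

Galindo [G] recently proved the "if" direction of (Loc). The "only if" direction was known when braids generate every $\operatorname{End}(X^{\otimes n})$ [RW1], and is left open in [G].

Property F holds for weakly group-theoretical categories [GN]. These include the weakly integral braided categories in which *every* simple object has prime-power dimension [NP].

### Results

A *unitary braided category* is a rigid C\*-tensor category with simple unit, direct sums, subobjects and a unitary braiding. It may have infinitely many simple objects. For a bicharacter $q:\mathbb Z^r\times\mathbb Z^r\to U(1)$, let $\mathcal F[\mathbb Z^r,q]$ be the category of $\mathbb Z^r$-graded objects of $\mathcal F$, with the braiding multiplied by $q$.

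**Theorem A.** *Let $\mathcal C$ be a finitely generated unitary braided category. There are a unitary braided fusion category $\mathcal F$, a symmetric bicharacter $q$ on some $\mathbb Z^r$, and a unitary braided tensor functor*
$$\Phi:\mathcal C\to\mathcal F[\mathbb Z^r,q].$$
*For simple $X$, all simple summands of $\Phi(X)$ have the same dimension. In particular, all dimensions in a unitary braided category are cyclotomic integers.*

Let $x_1,\dots,x_m$ be simple objects of $\mathcal F$, with repetitions allowed, and let $(q_{ij})$ be a symmetric matrix of phases. The operators $q_{ij}c_{x_i,x_j}$ define representations $\rho_n^{x,q}$ on the tensor powers of $x=\bigoplus x_i$. Their categorical trace is the framed link invariant
$$Z_{x,q}(L)=\sum_{\alpha:\pi_0(L)\to\{1,\dots,m\}}\ \prod_{K,K'}q_{\alpha(K)\alpha(K')}^{\operatorname{lk}(K,K')}\ \mathrm{RT}_{\mathcal F}(L;x_\alpha).$$
The product is over ordered pairs of components, $\operatorname{lk}(K,K)$ is the framing, and $\mathrm{RT}_{\mathcal F}$ is the coloured Reshetikhin–Turaev invariant.

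A *component* of $R$ is a minimal nonzero subspace $U\subseteq V$ with $R(U\otimes V)=V\otimes U$ and $R(V\otimes U)=U\otimes V$. The space $V$ is an orthogonal sum of components. We call $R$ *irreducible* if $V$ is a component.

**Theorem B.** *Let $R$ be a unitary R-matrix, and let $k\in\operatorname{End}(V)$ be its partial trace over the second factor.*

1. *The operator $k$ is invertible. With $\mu=|k|^{-1}$, the number $T_R(\hat\beta)=\operatorname{tr}(\rho^R_n(\beta)\mu^{\otimes n})$ is an invariant of the framed closure of $\beta\in B_n$.*
2. *On a component of dimension $u$, the operator $|k|^2$ is an integer dividing $u^2$.*
3. *There are a weakly integral unitary braided fusion category $\mathcal F$, data $x,q$ as above, and $\kappa=\bigoplus\kappa_i1_{x_i}$ with $\kappa_i>0$ and $\kappa_i^2\in\mathbb Z$, such that*
$$T_R=Z_{x,q},\qquad \operatorname{tr}\rho^R_n(\beta)=\operatorname{Tr}\big(\rho_n^{x,q}(\beta)\kappa^{\otimes n}\big),\qquad \ker\rho^R_n=\ker\rho_n^{x,q}.$$
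4. *For fixed $\dim V$, finitely many triples $(\mathcal F,x,\kappa)$ suffice in (3). The phases $q_{ij}$ are the only continuous parameters.*
5. *Conversely, every $Z_{x,q}$ with $\mathcal F$ weakly integral and unitary equals some $T_R$.*

When $\theta=k\mu$ is a scalar, for instance when $R$ is irreducible, $(R,\mu,\theta,1)$ is an enhanced Yang–Baxter operator. Its Turaev invariant is $\theta^{-w}T_R$, where $w$ is the exponent sum.

**Theorem C.** *If a simple object $X$ of a unitary braided fusion category is localized by a unitary R-matrix, then $d_X^2\in\mathbb Z$. Together with [G], this proves (Loc).*

**Theorem D.**

1. *(Img) holds for every $R$ whose components have prime-power dimensions, $1$ included. In particular it holds for all irreducible $R$ of prime-power dimension, and for all $R$ of dimension at most $5$.*
2. *The conjectures (Img) and (F) are equivalent.*

The implication (Img) ⇒ (F) is essentially due to [G]. Part (1) rests on the following theorem, which does not assume unitarity.

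**Theorem E.** *A braided fusion category over $\mathbb C$ generated by simple objects whose squared Frobenius–Perron dimensions are prime powers is weakly group-theoretical. Hence it has Property F.*

We do not prove (F) in general. The smallest case of (Img) left open is a component of dimension 6.

The proof of Theorem A plays a growth estimate against a gap estimate. The first is a quantitative form of the amenability of unitary braided categories, which goes back to Longo and Roberts [LR]. The second adapts the commutator argument behind the theorems of Jordan and Zassenhaus. Theorem E follows the strategy of Kazarin's theorem on conjugacy classes of prime-power size [K], and extends the categorical Burnside argument of [ENO2].

## 2. Conventions and standard facts

We write $\operatorname{tr}$ and $\operatorname{ptr}$ for the trace and right partial trace of matrices. We write $\operatorname{Tr}$ for the standard categorical trace, $\tau$ for its normalization, and $\|f\|_2^2=\tau(f^*f)$. Dimensions are $d_X$, twists are $\theta_X$, and $X^n=X^{\otimes n}$. The normalized partial trace of $c_{X,X}$ is $\theta_X/d_X$, and $\theta_X$ is unitary [LR, M1]. Put
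$$M_{X,Y}=c_{Y,X}c_{X,Y},\qquad s(X,Y)=\tau(M_{X,Y}),\qquad \chi_Y(X)=d_X\,s(X,Y).$$
For simple $Y$, the number $\chi_Y(X)$ is the scalar by which an $X$-coloured loop acts on $Y$. So $\chi_Y$ is a $*$-character of the commutative fusion algebra.

We have $|s|\le1$, and $s(X,Y)=1$ exactly when $M_{X,Y}=1$. In that case $X$ *centralizes* $Y$. An object that centralizes everything is *transparent*. Transparent simple objects have integer dimension and twist $\pm1$ [DR].

**De-equivariantization** [M1, §§3–4]. Let $\mathcal S\subseteq\mathcal C$ be a full rigid tensor subcategory of transparent objects with trivial twist. It need not be finite. There are a unitary braided category $\mathcal C\rtimes\mathcal S$ and a unitary braided functor $\iota:\mathcal C\to\mathcal C\rtimes\mathcal S$, preserving traces and twists, with these properties:

* Objects of $\mathcal S$ become multiples of $\mathbf 1$.
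* Every object is a summand of some $\iota X$.
* $\dim\operatorname{Hom}(\iota X,\iota Y)=\sum_{Z\in\operatorname{Irr}\mathcal S}d_Z\dim\operatorname{Hom}(Z\otimes X,Y)$.
* For simple $X$, the simple summands of $\iota X$ have equal dimensions.

**Fusion categories** [ENO1, EGNO]. Dimensions are cyclotomic integers, and twists are roots of unity. Every nonzero object has a positive tensor power containing $\mathbf 1$. There are countably many braided fusion categories up to equivalence. Weak integrality is equivalent to integrality of the global Frobenius–Perron dimension, and it provides a spherical structure with positive dimensions.

**Lemma 2.1.** *A fusion category generated by objects whose squared Frobenius–Perron dimensions are integers is weakly integral. For simple $X,Y$ and simple $Z\subseteq X\otimes Y$ in such a category, $d_Z/(d_Xd_Y)\in\mathbb Q$.*

*Proof.* Suppose $d_W^2\in\mathbb Z$, and let $g$ be a Galois automorphism. Then $g(d_W)=\pm d_W$, while $|g(d_Z)|\le d_Z$ for all $Z$. So $g(d_Z)=\pm d_Z$, with the same sign, for every summand $Z$ of $W$. Thus $d_Z/d_W\in\mathbb Q$. Apply this to words in the generators, and then to $X\otimes Y$. ∎

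## 3. Growth of braid algebras

**Lemma 3.1.** *Let $N_1\subseteq N_2\subseteq\cdots$ be finite-dimensional C\*-algebras with a common faithful tracial state and trace-preserving expectations $E_n:N_{n+1}\to N_n$. Let $\sigma_n\in N_{n+1}$ be unitaries satisfying the braid relations, with $\|E_n(\sigma_n)\|\le\lambda$. Let $D_n$ be the dimension of the unital algebra $\mathfrak B_n$ generated by $\sigma_1,\dots,\sigma_{n-1}$. Then*
$$D_{n+1}\ge\frac{n+1}{1+n\lambda^2}\,D_n .$$

*Proof.* Put $u_j=\sigma_j\sigma_{j+1}\cdots\sigma_n$ for $1\le j\le n$, and $u_{n+1}=1$. For $i<j$ the braid relations give
$$u_i^{-1}u_j=(\sigma_{j-1}\cdots\sigma_{n-1})\,\sigma_n^{-1}\,(\sigma_{n-1}^{-1}\cdots\sigma_i^{-1}).$$
Hence $\|E_n(u_i^*u_j)\|\le\lambda$.

Give $\mathfrak B_{n+1}$ the trace inner product, and let $P_j$ be the orthogonal projection onto $u_j\mathfrak B_n$. It has rank $D_n$, and $\|P_iP_j\|\le\lambda$ for $i\ne j$. So $G=\sum_jP_j$ satisfies
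$$\operatorname{tr}G=(n+1)D_n,\qquad\operatorname{tr}G^2\le(n+1)(1+n\lambda^2)D_n.$$
Finally, $D_{n+1}\ge\operatorname{rank}G\ge(\operatorname{tr}G)^2/\operatorname{tr}G^2$. ∎

Let $W$ be a nonzero object of dimension $d$ in a unitary braided category. Take $N_n=\operatorname{End}(W^n)$ and $\lambda=1/d$. Multiplying the inequalities gives
$$\frac{d^{2n}}{\binom{n+d^2-1}{n}}\le\dim\rho^W_n(\mathbb CB_n)\le\dim\operatorname{End}(W^n)\le d^{2n}.\tag{1}$$
The binomial coefficient grows polynomially in $n$.

**Proposition 3.2.** *The kernels of the representations $\rho_n^W$ determine the framed link invariant of $W$.*

*Proof.* By (1) they determine $d$. They also determine the normalized trace $t_n$ of the regular representation of $\mathfrak B_n=\rho_n^W(\mathbb CB_n)$. Every framed oriented link is a braid closure with the blackboard framing. So it suffices to show that $t_n(h)\to\tau(h)$ for self-adjoint $h\in\mathfrak B_j$.

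Let $\bar h\in\mathfrak B_n$ be the average of $\lfloor n/j\rfloor$ translates of $h$ on disjoint sets of strands. The translates are conjugate in $\mathfrak B_n$, so $t_n(\bar h)=t_n(h)$. Under $\tau$ they are bounded, independent and identically distributed.

Fix $\epsilon>0$, and let $p$ be the spectral projection on which $|\bar h-\tau(h)|>\epsilon$. By Hoeffding's inequality, $\tau(p)$ decays exponentially in $n$. Since $\dim\operatorname{Hom}(A,B)\le d_Ad_B$ for all objects $A,B$,
$$t_n(p)=\frac{\dim p\mathfrak B_n}{\dim\mathfrak B_n}\le\frac{\tau(p)\,d^{2n}}{\dim\mathfrak B_n}.$$
This tends to $0$ by (1), which proves the claim. ∎

## 4. Proof of Theorem A

Put $\varepsilon(X,Y)=1-|s(X,Y)|^2=\|M_{X,Y}-s(X,Y)\|_2^2$.

**Lemma 4.1.** *Let $X,Y$ be simple. There are numbers $w_Z\ge0$, indexed by the nontrivial simple summands $Z$ of $\bar X\otimes X$, such that $\sum_Zw_Z=\varepsilon(X,Y)$ and, for every simple $X'$,*
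$$\sum_Zw_Z\big(1-\operatorname{Re}s(Z,X')\big)\le2\,\varepsilon(X,Y)\,\varepsilon(X',Y).$$

*Proof.* For simple $Z$, let $H_Z\subseteq\operatorname{End}(X\otimes Y)$ be spanned by the morphisms
$$f=(a\otimes1_Y)(1_X\otimes b),\qquad a:X\otimes Z\to X,\quad b:Y\to Z\otimes Y.$$
By Frobenius reciprocity these spaces span $\operatorname{End}(X\otimes Y)$. Only $Z\subseteq\bar X\otimes X$ contribute, and $H_{\mathbf 1}=\mathbb C1$.

For $f\in\operatorname{End}(X\otimes Y)$ define two endomorphisms of $X\otimes X'\otimes Y$:
$$f^+=(1\otimes c_{X',Y})^{-1}(f\otimes1)(1\otimes c_{X',Y}),\qquad f^-=(1\otimes c_{Y,X'})(f\otimes1)(1\otimes c_{Y,X'})^{-1}.$$
For a spanning element of $H_Z$, naturality gives
$$f^+=(a\otimes1\otimes1)(1\otimes c_{X',Z}\otimes1)(1\otimes1\otimes b).$$
The same formula holds for $f^-$ with $c_{Z,X'}^{-1}$ in place of $c_{X',Z}$.

Let $g\in H_{Z'}$ be built from $a',b'$, and compute $\tau((g^-)^*f^+)$. The partial trace of $a'^*a$ over $X$ is a morphism $Z\to Z'$. It vanishes if $Z\not\cong Z'$ and is a scalar if $Z=Z'$. In the latter case the partial trace of $bb'^*$ over $Y$ is also a scalar, and what remains is the trace of $M_{X',Z}$.

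Taking $X'=\mathbf 1$ shows that the $H_Z$ are mutually orthogonal. In general we get $\tau((g^-)^*f^+)=s(Z,X')\,\tau(g^*f)$. So for arbitrary $f=\sum f_Z$,
$$\|f^+-f^-\|_2^2=2\sum_Z\|f_Z\|_2^2\,\big(1-\operatorname{Re}s(Z,X')\big).\tag{2}$$

Now take $f=M_{X,Y}-s(X,Y)$ and $w_Z=\|f_Z\|_2^2$. Then $f_{\mathbf 1}=0$. The operator $f^-$ is the conjugate of $f^+$ by the unitary $1\otimes M_{X',Y}$. Hence, with $h=1\otimes(M_{X',Y}-s(X',Y))$,
$$\|f^+-f^-\|_2=\|f^+h-hf^+\|_2 .$$
The partial traces of $f^*f$ and $ff^*$ over $X$ are scalars, because $Y$ is simple. Therefore $\|f^+h\|_2=\|hf^+\|_2=\|f\|_2\|h\|_2$. So the left side of (2) is at most $4\varepsilon(X,Y)\varepsilon(X',Y)$. ∎

Call a unitary braided category *reduced* if $\mathbf 1$ is its only transparent simple object of twist $1$. If $\psi,\psi'$ are transparent simple objects of twist $-1$, then $\psi\otimes\bar\psi'$ is a multiple of $\mathbf 1$. So there is at most one such object $\psi$, and it is invertible. Since $\theta_{\psi\otimes Y}=-\theta_Y$, we have:

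$(*)$ *In a reduced category, if $Y$ is simple, then $\mathbf 1$ is the only transparent simple summand of $\bar Y\otimes Y$.*

Let $\mathcal D_{\rm ad}$ be the subcategory of $\mathcal D$ generated by all $\bar Y\otimes Y$ with $Y$ simple. It is the trivial component of the universal grading [EGNO, §§3.6, 4.14].

**Theorem 4.2.** *Let $\mathcal D$ be reduced and finitely generated, with universal grading group $\Gamma$. Then $\mathcal D_{\rm ad}$ is a fusion category, and the degrees of invertible objects form a subgroup of finite index in $\Gamma$.*

*Proof.* Let $X_1,\dots,X_m$ be simple generators.

*Step 1: a gap.* By $(*)$ there is $\gamma>0$ such that $\sum_j(1-\operatorname{Re}s(Z,X_j))\ge\gamma$ for each of the finitely many nontrivial simple $Z\subseteq\bar X_i\otimes X_i$.

For simple $Y$ put $\varepsilon(Y)=\sum_i\varepsilon(X_i,Y)$. Summing Lemma 4.1 over $X=X_i$ and $X'=X_j$ gives
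$$\gamma\,\varepsilon(Y)\le2\varepsilon(Y)^2 .$$
If $\varepsilon(Y)=0$, then $s(X_i,\bar Y\otimes Y)=|s(X_i,Y)|^2=1$ for all $i$. So $\bar Y\otimes Y$ is transparent, and $Y$ is invertible by $(*)$.

Put $X=X_1\otimes\cdots\otimes X_m$ and $w=[\bar X][X]/d_X^2$. For every non-invertible simple $Y$ we conclude that
$$0\le\chi_Y(w)=\prod_i\big(1-\varepsilon(X_i,Y)\big)\le e^{-\gamma/2}.\tag{3}$$

*Step 2: invertible objects have positive density.* Let $W=\mathbf 1\oplus\bigoplus X_i$. Define probability measures on the simple objects by
$$P_N(Y)=d_Y\dim\operatorname{Hom}(Y,W^N)/d_W^N.$$
For simple $Z$ we have $\sum_YP_N(Y)\chi_Y(Z)=d_Z\,s(Z,W)^N$. The number $s(Z,W)$ is a convex combination of $1$ and the $s(Z,X_i)$, with positive weights. So $|s(Z,W)|<1$ unless $Z$ is transparent. For $a=\sum a_Z[Z]$ it follows that
$$\varphi(a):=\lim_{N\to\infty}\sum_YP_N(Y)\chi_Y(a)=a_{\mathbf 1}+a_\psi ,$$
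where the last term is omitted if $\psi$ does not exist.

Let $\pi=\limsup_NP_N(\text{invertible objects})$. By (3),
$$\frac{\dim\operatorname{End}(X^n)}{d_X^{2n}}\le\varphi(w^n)\le\pi+e^{-n\gamma/2}.$$
By (1), the left side decays at most polynomially. Hence $\pi>0$.

*Step 3: finiteness.* Take a finite set of simple objects $A$ of $\mathcal D_{\rm ad}$. Put $a=\sum d_A[A]$ and $\Delta=\sum d_A^2$. An invertible $Y$ centralizes $\mathcal D_{\rm ad}$, so $\chi_Y(a)=\Delta$. Thus
$$\pi\Delta^2\le\varphi(a^*a)\le2\Delta.$$
So $\Delta\le2/\pi$, and $\mathcal D_{\rm ad}$ is a fusion category.

The group $\Gamma$ is finitely generated and abelian. Suppose that the degrees of invertible objects had infinite index. Then some nonzero homomorphism $\Gamma\to\mathbb Z$ would vanish on them. Under $P_N$ this homomorphism is distributed as a sum of $N$ independent copies of a nonconstant random variable. The probability that such a sum vanishes tends to $0$, contradicting $\pi>0$. ∎

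*Proof of Theorem A.* Let $\mathcal S$ consist of all transparent objects of $\mathcal C$ with trivial twist. The category $\mathcal D=\mathcal C\rtimes\mathcal S$ is finitely generated.

It is also reduced. Indeed, suppose that $X$ is simple and that $Z\subseteq\iota X$ is simple and transparent with twist $1$. Then $\theta_X=1$, and $s(X,T)=s(Z,\iota T)=1$ for all $T\in\mathcal C$. So $X\in\mathcal S$ and $Z\cong\mathbf 1$.

Write $\deg:\Gamma\to\Gamma/\text{torsion}=\mathbb Z^r$. By Theorem 4.2 there are $N\ge1$ and invertible objects $l_1,\dots,l_r$ with $\deg l_i=Ne_i$. They generate a free abelian group $\Lambda$ that embeds in $\Gamma$ with some finite index $h$. For $l\in\Lambda$ and simple $Y$, the monodromy $M_{l,Y}$ is a scalar. These scalars define a bicharacter on $\Lambda\times\Gamma$ that is symmetric on $\Lambda\times\Lambda$.

Choose a symmetric bicharacter $q$ on $\mathbb Z^r$ with $q(Ne_i,Ne_j)^2=M_{l_i,l_j}$. Let $\mathcal D'$ be $\mathcal D$ with its braiding divided by $q$. The new monodromy bicharacter is trivial on $\Lambda\times\Lambda$. Hence the $h$-th powers of elements of $\Lambda$ are transparent in $\mathcal D'$, and the $2h$-th powers also have trivial twist.

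Let $\mathcal F$ be the de-equivariantization of $\mathcal D'$ by the group of $2h$-th powers. This group acts freely on the simple objects, so simple objects remain simple in $\mathcal F$. It has finitely many orbits, because each $\Gamma$-graded component has finitely many simple objects. So $\mathcal F$ is a fusion category.

Send a homogeneous object of $\mathcal D$ to its image in $\mathcal F$, placed in its degree in $\mathbb Z^r$. This is a unitary braided functor $\mathcal D\to\mathcal F[\mathbb Z^r,q]$. Its composite with $\iota$ is the required $\Phi$. Note that $\Phi$ preserves traces and is faithful. ∎

## 5. Proof of Theorem B

### 5.1. The category of a unitary R-matrix

Let $c_{m,n}$ be the operator by which $R$ braids $V^{\otimes m}$ past $V^{\otimes n}$. Define
$$A_n=\{f\in\operatorname{End}(V^{\otimes n}):\ c_{1,n}(1\otimes f)=(f\otimes1)c_{1,n},\ \ c_{n,1}(f\otimes1)=(1\otimes f)c_{n,1}\}.$$
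Related algebras appear in [CL]. Each $A_n$ is a $*$-algebra containing $\rho^R_n(B_n)$, and $A_m\otimes A_n\subseteq A_{m+n}$. So the $A_n$ are the endomorphism algebras of a braided category $\mathcal P$ with objects $0,1,2,\dots$ and no nonzero morphisms between different objects. The components of $R$ are the ranges of the minimal projections of $A_1$.

**Lemma 5.1.** *The right partial trace maps $A_{n+1}$ into $A_n$.*

*Proof.* Use normalized matrix traces throughout. Let $f\in A_{n+1}$ have partial trace $g$, and put $h=c_{1,n}(1\otimes g)c_{1,n}^*$. Let $R_{n+1}$ be $R$ acting on the factors $n+1$ and $n+2$. The first condition on $f$ reads
$$(c_{1,n}\otimes1)(1\otimes f)(c_{1,n}\otimes1)^*=R_{n+1}^*(f\otimes1)R_{n+1}.$$
Take the inner product with $g\otimes1\otimes1$, which commutes with $R_{n+1}$. This gives $\langle g\otimes1,h\rangle=\|g\|_2^2$. Since $\|h\|_2=\|g\|_2$, we get $h=g\otimes1$. The second condition is the first one for $R^{-1}$. ∎

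Let $k_n\in A_n$ be the partial trace of $c_{n,n}$ over the last $n$ factors, so that $k_1=k$.

**Lemma 5.2.** *The element $k_n$ is central in $A_n$ and invertible, and $k_{m+n}=c_{n,m}c_{m,n}(k_m\otimes k_n)$.*

*Proof.* For $f\in A_n$ and $c=c_{n,n}$,
$$k_nf=\operatorname{ptr}(c(f\otimes1))=\operatorname{ptr}((1\otimes f)c)=\operatorname{ptr}(c(1\otimes f))=\operatorname{ptr}((f\otimes1)c)=fk_n .$$

Next write $c_{m+n,m+n}=(1\otimes c_{m,n}\otimes1)(c_{m,m}\otimes c_{n,n})(1\otimes c_{n,m}\otimes1)$. Trace out the last $n$ factors. By naturality and the braid relation, the result is
$$(c_{n,m}\otimes1)(1\otimes c_{m,m})(c_{m,n}\otimes1)(1\otimes k_n\otimes1).$$
Tracing out the last $m$ factors gives the product formula.

It remains to show that $k$ is invertible. Suppose that its kernel projection $p\in A_1$ is nonzero. Then $R$ restricts to a unitary R-matrix on $pV$ with partial trace $pkp=0$. Lemma 3.1 with $\lambda=0$ gives $n!\le(\dim pV)^{2n}$ for all $n$, which is absurd. ∎

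**Proposition 5.3.** *There is a unitary braided category $\mathcal C_R$, generated by an object $\mathsf V$, with $\operatorname{End}(\mathsf V^n)=A_n$, $c_{\mathsf V,\mathsf V}=R$, and $\operatorname{Tr}(f)=\operatorname{tr}(f\mu^{\otimes n})$ for $f\in A_n$.*

*Proof.* By Lemma 5.2, $|k_n|^{-1}=\mu^{\otimes n}$ is central in $A_n$, and the unitaries $\theta_n=k_n\mu^{\otimes n}$ form a twist on $\mathcal P$. For $f\in A_{m+n}$ put
$$\operatorname{Tr}^n(f)=\operatorname{ptr}\big(f(1\otimes\mu^{\otimes n})\big)\in A_m,$$
tracing out the last $n$ factors.

These maps are $A_m$-bimodule maps, and they are cyclic for $A_n$. They compose correctly and commute with tensoring on the left. They also satisfy $\operatorname{Tr}^n(c_{n,n}^{\pm1})=\theta_n^{\pm1}$. So $\mathcal P$ is a traced balanced category in the sense of Joyal, Street and Verity. By their structure theorem [JSV], it embeds fully in a ribbon category $\operatorname{Int}\mathcal P$, in which $\operatorname{Tr}^n$ closes the last $n$ strands.

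We now construct the C\*-structure. Let $\mathcal G$ be the linear category of oriented ribbon graphs whose coupons have $n$ inputs and $n$ outputs and are labelled by elements of $A_n$, for any $n$. Let $\operatorname{ev}:\mathcal G\to\operatorname{Int}\mathcal P$ be the evaluation functor [T2, Chapter I]. Define an antilinear involution on $\mathcal G$ by reflecting in a horizontal plane, reversing orientations, and taking adjoints of labels. Crossings are unitary for this involution.

Suppose that all endpoints of a graph $f$ point upward. By Alexander's trick, $f$ is the right partial closure of a graph whose strands all run upward. Since $\operatorname{Tr}^n$ preserves adjoints, $\operatorname{ev}(f^*)=\operatorname{ev}(f)^*$.

Now let $f,g$ be arbitrary graphs with the same boundary. The boundary has equally many inputs and outputs, say $n$. Fix an isotopy of the boundary sphere that moves the inputs to the bottom and the outputs to the top. It turns $f,g$ into graphs $\tilde f,\tilde g$ of the previous kind.

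The closure of $f^*g$ is obtained by gluing $g$ to the mirror image of $f$ along the sphere. It is therefore isotopic to the closure of $\tilde f^*\tilde g$, and it evaluates to
$$\operatorname{tr}\big(\operatorname{ev}(\tilde f)^*\operatorname{ev}(\tilde g)\,\mu^{\otimes n}\big).$$
This form is positive semidefinite, and its null space is $\ker\operatorname{ev}$. The closures of $f^*f$ and $ff^*$ agree, so the null space is closed under $*$.

Thus $\mathcal G/\ker\operatorname{ev}$ is a rigid braided $*$-category with finite-dimensional morphism spaces and a faithful positive spherical trace. Its completion under direct sums and projections is $\mathcal C_R$. ∎

This proves B(1), since $T_R$ is the framed link invariant of $\mathsf V$.

### 5.2. Parts (2) and (3)

Apply Theorem A to $\mathcal C_R$. Decompose $\mathsf V$ into components, and decompose their images under $\Phi$ into simple objects. Forgetting degrees gives simple objects $x_1,\dots,x_m$ of $\mathcal F$. We may assume that they generate $\mathcal F$. Let $q_{ij}$ be the value of $q$ on their degrees.

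Let $U$ be a component of Hilbert space dimension $u$. The central element $|k|$ acts on it by a scalar $\kappa_U$, and $d_U=u/\kappa_U$. More generally, if a simple $Y\subseteq U^n$ is given by a projection $e\in A_n$, then
$$\kappa_U^n\,d_Y=\operatorname{rank}e\in\mathbb Z.\tag{4}$$

For some $n\ge1$, the image of $U^n$ in $\mathcal F$ contains $\mathbf 1$. So the image of some simple $Y\subseteq U^n$ contains $\mathbf 1$. All its simple summands then have dimension $1$, and $d_Y\in\mathbb Z$. By (4), $d_U^n\in\mathbb Q$.

Since $d_U$ is a real cyclotomic integer, its conjugates are real, so they equal $\pm d_U$. Hence $d_U^2\in\mathbb Z$ and $\kappa_U^2\in\mathbb Q$.

Write $\kappa_U^2=a/b$ in lowest terms. For every $n$ and every simple $Y\subseteq U^n$, equation (4) shows that the algebraic integer $d_Y^2$ is an integer divisible by $b^n$. If $m_Y$ are the multiplicities in $U^n$, then
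$$d_U^{2n}=\Big(\sum m_Yd_Y\Big)^2\ge b^n\sum m_Y^2=b^n\dim\operatorname{End}(U^n).$$
By (1), $b=1$. Since $u^2=\kappa_U^2d_U^2$, this proves B(2).

If $x_i$ comes from $U$, then $d_U$ is an integer multiple of $d_{x_i}$. Therefore
$$d_{x_i}^2\ \text{ is an integer dividing }u^2.\tag{5}$$
By Lemma 2.1, $\mathcal F$ is weakly integral. Put $\kappa_i=\kappa_U$. The identities in B(3) follow from Proposition 5.3, because $\Phi$ is braided, faithful and trace-preserving.

### 5.3. Part (4)

The unitary R-matrices on a fixed $V$ form a real algebraic set $\mathcal R$. By B(2), $\mu$ is one fixed polynomial in $k^*k$. So $T_R(\hat\beta)$ and $\operatorname{tr}\rho^R_n(\beta)$ are polynomial functions on $\mathcal R$.

For $\mathfrak d=(\mathcal F,x,\kappa)$, let $\mathcal R_{\mathfrak d}$ be the set of $R$ satisfying the first two identities of B(3) for some symmetric $q$ with entries in $\mathbb C^\times$. By Hilbert's basis theorem and Chevalley's theorem, it is the set of real points of a Zariski-constructible set. Countably many sets $\mathcal R_{\mathfrak d}$ cover $\mathcal R$.

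An irreducible real algebraic set is not a countable union of proper algebraic subsets. So in each irreducible algebraic subset of $\mathcal R$, some $\mathcal R_{\mathfrak d}$ is Zariski dense, and hence contains a nonempty Zariski-open subset. By Noetherian induction, finitely many $\mathcal R_{\mathfrak d}$ cover $\mathcal R$.

The entries of $q$ are automatically phases. Indeed,
$$\operatorname{tr}R^{2n}=\sum_{i,j}\kappa_i\kappa_j\,q_{ij}^{2n}\operatorname{Tr}(M_{x_i,x_j}^n)\qquad(n\in\mathbb Z).$$
The right side is a positive combination of $n$-th powers of numbers of modulus $|q_{ij}|^2$. Linear independence of the characters of $\mathbb Z$ forces $|q_{ij}|=1$. Finally, the kernels agree, because they are the null spaces of the same positive trace on $\mathbb CB_n$.

### 5.4. Part (5)

We use [G, Theorem 1.4]. It states that if $Y\neq0$ is an object of a unitary braided fusion category with $d_Y^2\in\mathbb Z$, then there are a finite-dimensional Hilbert space $V$ and injective unital $*$-homomorphisms $\Psi_n:\operatorname{End}(Y^n)\to\operatorname{End}(V^{\otimes n})$ compatible with tensor products.

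Let $y_i\in\mathcal F^{\boxtimes m}$ be $x_i$ in the $i$-th factor and $\mathbf 1$ elsewhere. Then $y_i\otimes y_j=y_j\otimes y_i$. The object $Y=\bigoplus x_i\boxtimes y_i$ has integer dimension $\sum d_{x_i}^2$. Put
$$R=\Psi_2\Big(\bigoplus_{i,j}q_{ij}\,c_{x_i,x_j}\boxtimes1\Big).$$
This is a unitary R-matrix. Braids act trivially on the $y$-factors, so $\ker\rho^R_n=\ker\rho_n^{x,q}$. Apply Proposition 3.2 in $\mathcal C_R$ and in $\mathcal F[\mathbb Z^m,q]$ to get $T_R=Z_{x,q}$. ∎

## 6. Proof of Theorem C

Let $W$ be an object that generates a unitary braided category. Let $L\in\operatorname{End}(W\otimes\bar W)$ be given by a loop coloured $\mathbf 1\oplus W$ around both strands, divided by $1+d_W$. It acts on a simple summand $Z$ by $s(Z,\mathbf 1\oplus W)$. As in Step 2 of Theorem 4.2, $L^N$ converges to the projection onto the transparent part of $W\otimes\bar W$.

Let $p_W\in\operatorname{End}(W)$ be the unnormalized right partial trace of this projection. It is self-adjoint and has two further properties.

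* Let $e$ project onto a simple summand $U$ of $W$. Then $\operatorname{Tr}(p_We)$ is the dimension of the transparent part of $U\otimes\bar W$, which is a positive integer.
* The numbers $\operatorname{Tr}(p_W^j)$ depend only on the framed link invariant of $W$. They are limits of linear combinations of its values, with coefficients depending only on $d_W$.

Now let $R$ localize the simple object $X$, and work in the subcategory generated by $X$. By Proposition 3.2, $X$ and $\mathsf V\in\mathcal C_R$ have the same framed link invariant. Since $X$ is simple, $p_X$ is a scalar $\lambda$. Therefore
$$\operatorname{Tr}\big((p_{\mathsf V}-\lambda)^2\big)=\operatorname{Tr}\big((p_X-\lambda)^2\big)=0,$$
and $p_{\mathsf V}=\lambda$.

For any component $U$ of $R$, both $\lambda d_X$ and $\lambda d_U$ are now positive integers. We showed in §5.2 that $d_U^2\in\mathbb Z$. So the algebraic integer $d_X^2$ is rational, and hence is an integer. ∎

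## 7. Blocks of modular categories and the proof of Theorem E

Let $\mathcal M$ be a modular category over $\mathbb C$, with $S_{ZY}=d_Zd_Ys(Z,Y)$ and $T=\operatorname{diag}(\theta_Y)$. Fix a prime $\ell$. Call a simple object *$\ell$-singular* if $\ell$ divides the order of its twist.

Embed the number field generated by the entries of $S$ and $T$ in a finite extension of $\mathbb Q_\ell$. Let $\mathcal O$ be the ring of integers of that extension and $\mathfrak m$ its maximal ideal. The characters $\chi_Y$ of the fusion ring $K(\mathcal M)$ take algebraic integer values. The next lemma is the analogue of Osima's theorem for finite groups.

**Lemma 7.1.** *Every idempotent of $K(\mathcal M)\otimes\mathcal O$ has coefficient $0$ at every $\ell$-singular $Z$.*

*Proof.* The ribbon category $\mathcal M$ has finitely many structure constants. So it is defined over a finitely generated field $\mathbb K$. The algebraic closure of $\mathbb Q$ in $\mathbb K$ is a number field. Let $\ell^c$ be the $\ell$-part of its degree.

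Let $W$ be the sum of all simple objects, and let $N=\ell^j$ with $j\ge c$. The rotation
$$\delta=c_{W,W^{N-1}}(\theta_W\otimes1)\in\operatorname{End}(W^N)$$
satisfies $\delta^N=\theta_{W^N}$. For a multi-index $\nu=(\nu_A)$, let $W_\nu\subseteq W^N$ be the sum of the words in which each simple $A$ occurs $\nu_A$ times. Then $\delta$ acts on $\operatorname{Hom}(Z,W_\nu)$ by a matrix over $\mathbb K$ whose $N$-th power is $\theta_Z$.

Each eigenvalue $\zeta$ is a root of unity of order divisible by $\ell^{j+1}$. So $[\mathbb K(\zeta):\mathbb K]=[\mathbb Q(\zeta):\mathbb Q(\zeta)\cap\mathbb K]$ is divisible by $\ell^{j-c}$. Factoring the characteristic polynomial over $\mathbb K$ shows that $\ell^{j-c}$ divides $\dim\operatorname{Hom}(Z,W_\nu)$.

If $e=\sum e_A[A]$ is idempotent, then $e=e^N$. Hence
$$e_Z=\sum_\nu\dim\operatorname{Hom}(Z,W_\nu)\prod_Ae_A^{\nu_A}\in\ell^{j-c}\mathcal O.$$
Let $j\to\infty$. ∎

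Define the *principal block* $B$ and a subset $B^*$ by
$$B=\{Y:\chi_Y\equiv\chi_{\mathbf 1}\bmod\mathfrak m\},\qquad B^*=\{Y\in B:\theta_Y\text{ has }\ell\text{-power order}\}.$$

**Proposition 7.2 (block orthogonality).** *If $Z$ is $\ell$-singular, then*
$$\sum_{Y\in B}d_YS_{ZY}=\sum_{Y\in B^*}d_YS_{ZY}=0.$$

*Proof.* The finite commutative $\mathcal O$-algebra $K(\mathcal M)\otimes\mathcal O$ is a product of local rings. Let $e$ be the unit of the factor through which $\chi_{\mathbf 1}\bmod\mathfrak m$ factors. Then $\chi_Y(e)$ is $1$ for $Y\in B$ and $0$ otherwise. Orthogonality of $S$ and Lemma 7.1 give
$$\sum_{Y\in B}d_YS_{ZY}=\sum_Yd_Y^2\,\chi_Y(e[Z])=\dim(\mathcal M)\,e_{\bar Z}=0.$$

Factor $T=T_\ell T_{\ell'}$ into its parts of $\ell$-power order and of order prime to $\ell$. We have shown that the vector $v=(d_Y1_B(Y))_Y$ is fixed by $S^{-1}T_\ell S$.

By the congruence theorem of Ng and Schauenburg [NS], the projective representation defined by $S$ and $T$ factors through $SL_2(\mathbb Z/n)$, where $n$ is the order of $T$. By the Chinese remainder theorem, $S^{-1}T_\ell S$ and $T_{\ell'}$ therefore commute up to a scalar. Their orders are coprime, so they commute.

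Hence the projection of $v$ to the fixed space of $T_{\ell'}$ is also fixed by $S^{-1}T_\ell S$. This is the assertion for $B^*$. ∎

*Proof of Theorem E.* We use two results of Etingof, Nikshych and Ostrik [ENO2, Proposition 4.1 and Theorem 1.6]. First, weakly group-theoretical categories are closed under Deligne products, quotients, subcategories, graded extensions and equivariantizations. Second, fusion categories of Frobenius–Perron dimension $p^aq^b$, for primes $p,q$, are solvable, and so are weakly group-theoretical.

*Step 1: reductions.* Let $\mathcal F$ be the given category. It is weakly integral by Lemma 2.1. It is a quotient of the Deligne product of the subcategories generated by the individual generators. So we may assume that all generators have $d^2$ a power of one prime $p$.

De-equivariantize by the transparent objects of trivial twist [DGNO, §4]. Each generator splits into simple objects of equal dimension, so the hypothesis persists. We may thus assume that the only transparent simple objects of $\mathcal F$ are $\mathbf 1$ and possibly an invertible $\psi$ of twist $-1$.

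Let $\mathcal M$ be the Drinfeld center of $\mathcal F$. It is modular and weakly integral. It contains $\mathcal F$ and $\mathcal F^{\rm rev}$ as each other's centralizers, and their intersection is the transparent subcategory of $\mathcal F$ [M2, §7]. Let $\mathcal X$ be the set of generators of both copies. A simple object of $\mathcal M$ that centralizes $\mathcal X$ is then $\mathbf 1$ or $\psi$.

Fix a prime $\ell\notin\{2,p\}$. Let $G_\ell$ be the Sylow $\ell$-subgroup of the group of invertible objects of $\mathcal M$.

*Step 2: if $Y\in B$ and $p\nmid d_Y^2$, then $Y$ is invertible.* Let $X\in\mathcal X$ and $s=s(X,Y)$. Since $\chi_Y(X)\equiv d_X\not\equiv0$, we have $s\ne0$. Both $d_Xs$ and $d_Ys$ are algebraic integers, and $d_X^2,d_Y^2$ are coprime. So $s$ is an algebraic integer.

By Lemma 2.1, $s$ is a rational convex combination of the roots of unity $\theta_Z/(\theta_X\theta_Y)$, for $Z\subseteq X\otimes Y$. So all its conjugates have modulus at most $1$. Its norm is a nonzero integer, which forces $|s|=1$.

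Thus $\bar Y\otimes Y$ centralizes $\mathcal X$, and its summands are among $\mathbf 1$ and $\psi$. If $\psi$ exists, then $\chi_Y(\psi)=\pm1$ is congruent to $1$, and so equals $1$ because $\ell$ is odd. Then $\theta_{\psi\otimes Y}=-\theta_Y$, so $\psi$ does not occur in $\bar Y\otimes Y$. Hence $Y$ is invertible.

*Step 3: the invertible objects in $B^*$ are exactly the elements of $G_\ell$.* For simple $Z$, the function $s(Z,\cdot)$ is a character of the group of invertible objects. Roots of unity of $\ell$-power order are congruent to $1$, so $G_\ell\subseteq B$. The identity $\theta_{Y^n}=\theta_Y^{n^2}$ for invertible $Y$ gives $G_\ell\subseteq B^*$.

Conversely, let $Y\in B^*$ be invertible. Write $Y=Y_\ell\otimes Y'$, with $Y_\ell\in G_\ell$ and $Y'$ of order prime to $\ell$. For $X\in\mathcal X$, the root of unity $s(X,Y')$ is congruent to $1$ and has order prime to $\ell$. So it equals $1$, and $Y'$ is $\mathbf 1$ or $\psi$. The orders of $Y_\ell$ and $Y'$ are coprime, so $\theta_Y=\theta_{Y_\ell}\theta_{Y'}$. This excludes $\psi$.

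*Step 4: no $\ell$-singular object centralizes $G_\ell$.* Suppose that $Z$ is such an object. Divide the identity of Proposition 7.2 by $d_Z$. By Steps 2 and 3,
$$0=\sum_{Y\in B^*}d_Y\chi_Z(Y)=|G_\ell|+\sqrt p\cdot(\text{an algebraic integer}).$$
This is impossible, because $p\nmid|G_\ell|$.

*Step 5: conclusion.* Let $G=\prod_{\ell\ne2,p}G_\ell$, and let $\mathcal N$ be its centralizer in $\mathcal M$. By Step 4, all twists in $\mathcal N$ have orders of the form $2^ap^b$.

By the double centralizer theorem, the transparent simple objects of $\mathcal N$ lie in $G$. Since $|G|$ is odd, they have trivial twist. De-equivariantizing by them gives a weakly integral modular category $\mathcal N_0$ whose twists are among those of $\mathcal N$.

The Cauchy theorem for modular categories [BNRW, Theorem 3.9] says that the global dimension and the order of $T$ have the same prime ideal divisors. So $\dim\mathcal N_0$ has no prime divisors other than $2$ and $p$, and $\mathcal N_0$ is weakly group-theoretical.

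Now $\mathcal N$ is an equivariantization of $\mathcal N_0$. The category $\mathcal M$ is an extension of $\mathcal N$ graded by the characters of $G$, and $\mathcal F\subseteq\mathcal M$. So $\mathcal F$ is weakly group-theoretical. It has Property F by [GN, Theorem 7.2]. ∎

## 8. Proof of Theorem D

Take $(\mathcal F,x,q)$ as in §5.2, and suppose that $\mathcal F$ has Property F. By B(3), $\rho^R_n(B_n)\cong\rho_n^{x,q}(B_n)$.

The pure braids that act trivially on $x^n$ in $\mathcal F$ form a subgroup of finite index in $B_n$. Under $\rho_n^{x,q}$, such a braid acts on each summand $x_{i_1}\otimes\cdots\otimes x_{i_n}$ by a monomial in the $q_{ij}^{\pm1}$. So $\rho^R_n(B_n)$ is virtually abelian.

If $R$ has finite order, then so does each $q_{ij}^2M_{x_i,x_j}$. The operator $M_{x_i,x_j}$ also has finite order, since twists in $\mathcal F$ are roots of unity. Hence the $q_{ij}$ are roots of unity, and $\rho^R_n(B_n)$ is finite. This proves (F) ⇒ (Img).

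If the components of $R$ have prime-power dimensions, then (5) shows that every $d_{x_i}^2$ is a prime power. By Theorem E, $\mathcal F$ has Property F. This proves part (1).

Finally, assume (Img), and let $x$ be a nonzero object of a weakly integral unitary braided fusion category. The construction of §5.4 with $q_{ij}=1$ gives a unitary R-matrix $R$ that localizes $x$. It has finite order, because $c_{x,x}$ does. So $\rho^x_n(B_n)\cong\rho_n^R(B_n)$ is finite, and (F) holds. ∎
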